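\documentclass{amsart}

\usepackage[all]{xy}
\usepackage{amssymb}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\Alg}{\mathrm{Alg}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\newtheorem{hypo}[thm]{Hypothesis}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

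\begin{document}

\title{Metabelian $p$-groups and their modular group algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a field of odd characteristic $p$, and let $G$ be a finite $p$-group.
We show that the algebra $kG$ determines whether $G$ is metabelian, and that for
metabelian $G$ it determines the complex group algebra $\C G$. More generally,
$kG$ determines $\C[G/G'']$, together with the class numbers and the orders of the
mutual commutators of all subgroups containing $G'$. The proof joins the gradings
defined by two group bases by a connected family, and lifts this family to
characteristic $0$.
\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

Let $k$ be a field of characteristic $p>0$, and let $G$ and $H$ be finite
$p$-groups whose group algebras $kG$ and $kH$ are isomorphic over $k$. We write
$G'$ and $G''$ for the first and second derived subgroups of $G$, so that $G$ is
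metabelian when $G''=1$. The modular isomorphism problem asks whether $G$ and $H$
must be isomorphic. Garc\'ia-Lucas, Margolis and del R\'io \cite{GMR} found
counterexamples for $p=2$. For odd $p$ the problem is open, and even very coarse
properties of $G$ are not known to pass to $H$.

It is clear that $H$ is abelian if $G$ is. We are concerned with the next step of
the derived series.

\begin{question}
\label{q:meta}
If $G$ is metabelian, must $H$ be metabelian?
\end{question}

Since $kG$ determines the number of irreducible complex characters of $G$, it is
natural to ask about their degrees as well.

\begin{question}
\label{q:degrees}
Do $G$ and $H$ have the same irreducible character degrees, counted with
multiplicity? Equivalently, is $\C G\cong \C H$?
\end{question}

For all odd $p$ and all $k$, we answer Question \ref{q:meta}, and we answer
Question \ref{q:degrees} for metabelian groups. Here are the two main theorems.

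\begin{thm}
\label{thm:main1}
Suppose that $p$ is odd and $kG\cong kH$. Then
$$\C[G/G'']\cong \C[H/H''].$$
In particular, if $G$ is metabelian, then $H$ is metabelian and $\C G\cong\C H$.
\end{thm}

Let $\cl(U)$ denote the number of conjugacy classes of a finite group $U$.

\begin{thm}
\label{thm:main2}
Suppose that $p$ is odd and $kG\cong kH$. There is an isomorphism
$\iota\colon G/G'\to H/H'$ such that the induced bijection $U\mapsto U^\iota$,
from subgroups of $G$ containing $G'$ to subgroups of $H$ containing $H'$, has the
following properties:
\begin{enumerate}
\item $\cl(U)=\cl(U^\iota)$ for every $U$;
\item for all subgroups $U_1,V_1,\ldots,U_s,V_s$ containing $G'$, one has
$$\bigl|[U_1,V_1]\cdots[U_s,V_s]\bigr|=
\bigl|[U_1^\iota,V_1^\iota]\cdots[U_s^\iota,V_s^\iota]\bigr|.$$
\end{enumerate}
\end{thm}

Much work has gone into finding properties of $G$ that are determined by $kG$. We
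refer to the surveys of Sandling \cite{Sa85} and Margolis \cite{Ma}, and to the
lists of invariants in \cite{MM} and \cite{MS}. The earlier result closest to
Question \ref{q:meta} is that $kG$ determines the successive quotients of the
dimension series of $G'$; see \cite[\S 6]{Sa85} and \cite[Prop.~2.4]{MS}. This
gives $G'\cong H'$ when both groups are assumed to be metabelian. These quotients
do not detect commutativity, however: for odd $p$ they agree for the two groups of
order $p^3$ and exponent $p^2$. When $k=\F_p$, Sandling \cite{Sa89} showed that
$G/(G')^p[G',G]$ is determined, and Tuzzolo \cite{Tu} has recently shown for odd
$p$ that $G$ is determined if its $(p+1)$st dimension subgroup is trivial. To our
knowledge, neither $|G''|$ nor the character degrees of a general metabelian group
were known to be determined, even for $k=\F_p$.

Over the $p$-adic integers the situation is much better, since $\Z_pG$ determines
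$G$ by the theorem of Roggenkamp and Scott \cite{RS} and Weiss \cite{We}. The same
contrast appears for blocks, where Morita equivalences in characteristic $0$
preserve decomposition matrices; see the discussion by Navarro and Sambale
\cite[\S 1]{NS}. An isomorphism $kG\cong kH$ need not lift to characteristic $0$.
We show instead that $kH$, graded by $H/H'$, is a degeneration of the group algebra
of $G$ in characteristic $0$, graded by $G/G'$. This yields inequalities between
invariants of $G$ and $H$, and exchanging the two groups turns them into equalities.

To compare the gradings we use the idea of moving tori in a restricted Lie algebra,
which goes back to Winter \cite{Wi} and Premet \cite{Pr}. The tori of maximal
dimension form an irreducible variety by work of Farnsteiner and Voigt
\cite{FV,Fa}, and Lemma \ref{lem:lie} is a variant of this fact. We need an
extension to diagonalizable group schemes of arbitrary height.

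We now describe the plan of the paper.

In \S\ref{s:deform} we study the scheme of associative products near a group
algebra. We show that the component containing the group algebra in characteristic
$0$ has a smooth branch at $kG$. This rests on an unobstructedness statement for
$\Z G$ (Theorem \ref{thm:unobs}), whose proof uses topological $K$-theory.

In \S\ref{s:tori} we prove that the gradings by $G/G'$ and $H/H'$ can be joined by
a connected family. This is deduced from Theorem \ref{thm:linked}, a result on
group schemes with an involution, which we prove by induction using Frobenius
quotients.

In \S\ref{s:main} we combine these results to prove Theorems \ref{thm:main2} and
\ref{thm:main1}. Other consequences are collected in \S\ref{s:further}.

\section{Deformations of group rings}
\label{s:deform}

Extending scalars, we assume from now on that $k$ is algebraically closed. Let $W$
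be the ring of Witt vectors over $k$, and let $K$ be its field of fractions. In
this section $p$ is any prime and $G$ is any finite group.

Let $M$ be the free $W$-module with basis $G$. The associative products on $M$ form
a closed subscheme $\Alg$ of the affine space $\Hom(M\otimes M,M)$ over $W$. The
group scheme $\Gamma=\GL(M)$ acts on $\Alg$ by transport of structure. The product
$\mu_0$ of the group ring is a $W$-point of $\Alg$, and we denote its reduction by
$x\in\Alg(k)$. The stabilizer of $x$ in $\Gamma_k$ is the automorphism group scheme
$\Aut(kG)$, which need not be reduced.

The Hochschild $2$-cocycles of $\Z G$ form a direct summand of the free abelian
group $\Hom(\Z G\otimes\Z G,\Z G)$. Fix a basis $c_1,\ldots,c_r$ of this summand.
The tangent space of $\Alg_K$ at $\mu_0$ is spanned by the $c_i$, and the
differential of the orbit map is, up to sign, the Hochschild coboundary \cite{Ge}.
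Since $KG$ is separable, this differential is surjective. Hence the
$\Gamma_K$-orbit $O$ of $\mu_0$ is open in $\Alg$, and it is smooth of dimension $r$
over $K$. Let $X$ be its reduced closure in $\Alg$, and let $Y\to X$ be the
normalization. As $\Gamma$ is smooth over $W$, it acts on both $X$ and $Y$.

We postpone the proof of the next theorem to the appendix, \S\ref{s:appendix}.

\begin{thm}
\label{thm:unobs}
There is an associative product on the free $\Z[[t_1,\ldots,t_r]]$-module with
basis $G$ which is congruent to $\mu_0+\sum_i t_ic_i$ modulo $(t_1,\ldots,t_r)^2$.
\end{thm}

\begin{lemma}
\label{lem:branch}
There is a point $y_0\in Y(W)$ above $\mu_0$ whose reduction $y\in Y(k)$ has the
following properties:
\begin{enumerate}
\item $Y$ is smooth over $W$ at $y$;
\item the identity component of the group scheme $\Aut(kG)$ fixes $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $R=W[[t_1,\ldots,t_r]]$. Theorem \ref{thm:unobs} gives a morphism
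$\Spec R\to\Alg$. The inverse image of $O$ is open and contains the prime
$(t_1,\ldots,t_r)$, so it is dense. Thus the morphism factors through $X$.

The $c_i$ are part of a basis of $\Hom(M\otimes M,M)$. There are therefore affine
linear functions on $\Alg$ whose pullbacks are congruent to $t_1,\ldots,t_r$ modulo
terms of degree at least $2$. It follows that $\widehat{\mathcal{O}}_{X,x}\to R$ is
surjective. Both rings have dimension $r+1$, because $X$ is integral with generic
fibre of dimension $r$. So the kernel is a minimal prime.

The scheme $X$ is excellent, so $Y\to X$ is finite and normalization commutes with
completion. Since $R$ is normal, there is a point $y$ above $x$ with
$\widehat{\mathcal{O}}_{Y,y}=R$. This proves (1), and setting all $t_i=0$ gives
$y_0$. The surjectivity of $\widehat{\mathcal{O}}_{X,x}\to R$ also shows that $y$
is an isolated reduced point of the fibre of $Y$ over $x$. The group scheme
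$\Aut(kG)$ acts on this fibre, and (2) follows.
\end{proof}

All fixed point loci in this paper are taken in the sense of schemes. We will use
the following standard result twice; see \cite[Prop.~A.8.10]{CGP}.

\begin{lemma}
\label{lem:fixed}
Let $\Delta$ be a finite linearly reductive group scheme over $k$, or a finite
diagonalizable group scheme over $W$. If $\Delta$ acts on a smooth separated scheme
$V$ over the same base, then $V^\Delta$ is closed in $V$ and smooth over the base.
A smooth equivariant morphism of two such schemes induces a smooth morphism of
their fixed point schemes.
\end{lemma}

\section{Connecting the gradings defined by two group bases}
\label{s:tori}

In this section $p$ is odd. All group schemes are affine and of finite type over
$k$, unless another base is indicated. If $T$ is finite, the homomorphisms from $T$
to a group scheme $\cG$ form an affine scheme $\Hom(T,\cG)$ of finite type, and the
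closed immersions form an open subscheme $\Emb(T,\cG)$.

We call two finite diagonalizable subgroup schemes $T,T'\subset\cG$ \emph{linked}
if the connected component of $\Emb(T,\cG)$ which contains the inclusion also
contains an embedding with image $T'$. This is an equivalence relation.

Suppose that $\theta$ is an automorphism of $\cG$ with $\theta^2=1$. An element
$\xi\in\Lie(\cG)$ is \emph{odd} if $\theta\xi=-\xi$. A homomorphism $f$ from a
commutative group scheme to $\cG$ is \emph{odd} if $\theta(f(t))=f(t)^{-1}$ for all
points $t$. We consider the following situation.

\begin{hypo}
\label{hyp:odd}
We are given a $\theta$-stable closed subgroup scheme $\cG_0\subset\cG$ such that
every odd element of the restricted Lie algebra $\Lie(\cG_0)$ is $p$-nilpotent.
\end{hypo}

A subgroup scheme $T\subset\cG$ is \emph{admissible} if it is finite, connected and
diagonalizable, its inclusion is odd, and $T\to\cG/\cG_0$ is an isomorphism.

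\begin{thm}
\label{thm:linked}
Under Hypothesis \ref{hyp:odd}, any two admissible subgroup schemes are linked.
\end{thm}

The proof requires three lemmas. The application to group algebras is made in
\S\ref{ss:apply}.

\begin{lemma}
\label{lem:family}
Let $B$ be a connected reduced scheme of finite type over $k$. Let
$\cT\subset\cG\times B$ be a closed subgroup scheme which is finite and flat over
$B$ and has diagonalizable closed fibres. Then $\cT$ becomes a constant family on a
connected finite \'etale cover of $B$. In particular, its closed fibres are linked.
\end{lemma}

\begin{proof}
As $B$ is reduced, commutativity can be checked on closed fibres. So $\cT$ is
commutative. Its Cartier dual is finite and flat with \'etale fibres, hence is
finite \'etale, and it becomes constant on a connected finite \'etale cover.
\end{proof}

\begin{lemma}
\label{lem:lie}
Suppose that every toral subalgebra of $\Lie(\cG)$ consisting of odd elements has
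dimension at most $d$. Let $S_0$ and $S_1$ be the images of two odd embeddings
$\mu_p^d\to\cG$. Then there is a family of odd embeddings
$g_b\colon\mu_p^d\to\cG$, parametrized by an irreducible curve, two members of
which have images $S_0$ and $S_1$.
\end{lemma}

\begin{proof}
For $i=0,1$ choose a generator $\xi_i$ of the restricted Lie algebra $\Lie(S_i)$.
For instance, take a linear combination of a toral basis whose coefficients are
linearly independent over $\F_p$. For $s\in k$ and $N\ge\dim\Lie(\cG)$, put
$$\eta_s=\bigl((1-s)\xi_0+s\xi_1\bigr)^{[p]^N}.$$
This element is odd and semisimple, so it generates a toral subalgebra
$\mathfrak{t}_s$ consisting of odd elements. We have
$\mathfrak{t}_i=\Lie(S_i)$ for $i=0,1$.

The elements $\eta_s^{[p]^j}$ with $0\le j<d$ depend polynomially on $s$. They are
linearly independent on an open subset $B\subset\mathbb{A}^1$ containing $0$ and
$1$. Since $\dim\mathfrak{t}_s\le d$, they span $\mathfrak{t}_s$ for $s\in B$. Thus
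the $\mathfrak{t}_s$ form a bundle of restricted subalgebras over $B$. By the
correspondence between restricted Lie algebras and group schemes of height at most
one \cite[Exp.~VII$_{\mathrm A}$, \S 7]{SGA3}, this bundle defines a finite flat
closed subgroup scheme of $\cG\times B$. Its fibres are isomorphic to $\mu_p^d$ and
are inverted by $\theta$. Now apply Lemma \ref{lem:family}.
\end{proof}

The next lemma does not assume that $\pi$ is smooth. We will apply it to a
Frobenius morphism.

\begin{lemma}
\label{lem:open}
Let $\pi\colon\cK\to\overline\cK$ be a faithfully flat homomorphism, and let
$\Delta$ be a finite linearly reductive group scheme. Then the map
$$\Hom(\Delta,\cK)(k)\longrightarrow\Hom(\Delta,\overline\cK)(k)$$
is open for the Zariski topology.
\end{lemma}

\begin{proof}
Fix $f\colon\Delta\to\cK$ and put $\overline f=\pi f$. Choose embeddings of $\cK$
and $\overline\cK$ into general linear groups $\cV_1$ and $\overline\cV$. Using
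$\pi$ in the second factor, embed $\cK$ in $\cV=\cV_1\times\overline\cV$. A
quotient of a smooth group by a closed subgroup scheme is smooth. The projection
$$\cV/\cK\longrightarrow\overline\cV/\overline\cK$$
is therefore a morphism of smooth varieties. It is a smooth morphism, because its
pullback along the faithfully flat map $\overline\cV\to\overline\cV/\overline\cK$
is the projection from $(\cV_1/\ker\pi)\times\overline\cV$. Let $\Delta$ act by
left translation through $f$ and $\overline f$. By Lemma \ref{lem:fixed}, the map
$$F=(\cV/\cK)^\Delta\longrightarrow\overline F=(\overline\cV/\overline\cK)^\Delta$$
is smooth.

The inverse image $P$ of $F$ in $\cV$ is the scheme of those $v$ for which
$v^{-1}fv$ takes values in $\cK$. Define $\overline P\subset\overline\cV$ in the
same way. Conjugation gives the horizontal maps in the commutative square
$$
\xymatrix{
P\ar[r]\ar[d]&\Hom(\Delta,\cK)\ar[d]\\
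\overline P\ar[r]&\Hom(\Delta,\overline\cK).
}
$$
The map $P\to F\times_{\overline F}\overline P$ is a $\pi$-equivariant map from a
$\cK$-torsor over $F$ to a $\overline\cK$-torsor over $F$, so it is flat. Hence the
left vertical map is flat. The bottom map is a base change of the orbit map
$\overline\cV\to\Hom(\Delta,\overline\cV)$. This orbit map is smooth, since
representations of a linearly reductive group scheme are rigid.

The composite $P\to\Hom(\Delta,\overline\cK)$ is thus flat and of finite type, and
so it is open. The top map sends $1$ to $f$. Consequently the image of every
neighborhood of $f$ contains a neighborhood of $\overline f$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:linked}}
Let $T$ and $T'$ be admissible, and put $Z=\cG/\cG_0$. We use induction on the
length of the finite scheme $Z$. There is nothing to prove if the length is $1$.

Write $T\cong\prod_i\mu_{p^{e_i}}$ with all $e_i\ge1$. The coordinate ring of $Z$
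determines the $e_i$, so they are the same for all admissible subgroups. Let $e$ be
the largest of them, let $d$ be its multiplicity, and put $q=p^{e-1}$. We write
$T^q\cong\mu_p^d$ for the image of the $q$th power map on $T$. Our first aim is to
arrange that $T^q=(T')^q$.

Let $\overline\cG$ be the image of the relative Frobenius homomorphism
$\cG\to\cG^{(q)}$, which is the identity if $q=1$. The map
$\pi\colon\cG\to\overline\cG$ is faithfully flat and bijective on $k$-points, and
$\theta$ induces an involution of $\overline\cG$. On the character group of a
diagonalizable group, Frobenius is multiplication by $q$. Hence
\begin{equation}
\label{eq:frob}
\pi(T)=(T^q)^{(q)}\subset\cG^{(q)},
\end{equation}
and the same formula holds for every admissible subgroup.

The map $\overline\cG\to Z^{(q)}$ factors through the scheme-theoretic image of
$Z\to Z^{(q)}$, whose tangent space has dimension $d$. Therefore
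$\Lie(\overline\cG)\cap\Lie(\cG_0^{(q)})$ has codimension at most $d$ in
$\Lie(\overline\cG)$. By Hypothesis \ref{hyp:odd}, this intersection contains no
nonzero odd semisimple element. So Lemma \ref{lem:lie} applies to $\overline\cG$.
We obtain an irreducible curve $B$ and a family of odd embeddings
$g_b\colon\mu_p^d\to\overline\cG$, such that $g_{b_0}$ and $g_{b_1}$ have images
$\pi(T)$ and $\pi(T')$ for suitable $b_0,b_1\in B(k)$.

Let $\cH\subset\Hom(T,\cG)$ and $\overline\cH\subset\Hom(T,\overline\cG)$ be the
closed subschemes of odd homomorphisms. We claim that $\cH(k)\to\overline\cH(k)$ is
open. Let $\sigma$ generate a group of order $2$, acting on $T$ by inversion and on
$\cG$ and $\overline\cG$ by $\theta$. Since $p$ is odd,
$\Delta=T\rtimes\langle\sigma\rangle$ is linearly reductive. Odd homomorphisms
$T\to\cG$ are the same as homomorphisms $\Delta\to\cG\rtimes\langle\sigma\rangle$
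that send $\sigma$ to $\sigma$, and likewise for $\overline\cG$. Because $\pi$ is
bijective on $k$-points, $\cH(k)$ is the full inverse image of $\overline\cH(k)$
under the map of Lemma \ref{lem:open} for these semidirect products. The claim
follows.

The points $f\in\cH$ for which $T\xrightarrow{f}\cG\to Z$ is an isomorphism form an
open subset. Let $\cH_0$ be the connected component of this subset which contains
the inclusion. The image of each $f\in\cH_0(k)$ is admissible and linked to $T$.
Write $\pi|_T=g_{b_0}\rho$, where $\rho\colon T\to\mu_p^d$ is a quotient map. Then
$b\mapsto g_b\rho$ is a morphism $B\to\overline\cH$. By the claim, $g_b\rho$ lifts
to $\cH_0(k)$ for all but finitely many $b\in B(k)$.

The same argument applies to $T'$, and we choose a point $b$ that works for both.
After replacing $T$ and $T'$ by admissible subgroups linked to them, we then have
$\pi(T)=\pi(T')$. Since $k$ is perfect, (\ref{eq:frob}) gives $T^q=(T')^q$. Call
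this nontrivial subgroup $S$.

Let $\cC$ be the scheme-theoretic centralizer of $S$ in $\cG$, and put
$\cC_0=\cC\cap\cG_0$. Both are stable under $\theta$. As $\cC$ contains $T$ and
$T'$, the multiplication maps $T\times\cC_0\to\cC$ and $T'\times\cC_0\to\cC$ are
isomorphisms. It follows that $\cC_0$ embeds in $\cC/S$, that this pair satisfies
Hypothesis \ref{hyp:odd}, and that $T/S$ and $T'/S$ are admissible for it. By
induction they are linked in $\cC/S$.

Take a family of embeddings of $T/S$ into $\cC/S$, over a connected reduced base,
which joins them. The inverse images in $\cC$ form a finite flat family of subgroup
schemes containing $T$ and $T'$. Each closed fibre is a central extension of $T/S$
by $S$. Its commutator pairing is a homomorphism from the connected group scheme
$T/S$ to the \'etale group scheme $\Hom(T/S,S)$, so it is trivial. The fibre is
therefore commutative. Its Cartier dual is an extension of \'etale group schemes,
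so the fibre is diagonalizable. By Lemma \ref{lem:family}, $T$ and $T'$ are linked.
This proves Theorem \ref{thm:linked}. \qed

\subsection{Application to group algebras}
\label{ss:apply}
Let $G$ be a finite $p$-group, and let $T_G$ be the diagonalizable group scheme
with character group $G/G'$. A point $\chi$ of $T_G$ acts on the group algebra by
$g\mapsto\chi(g)g$. This embeds $T_G$ in $\Aut(kG)$, and the weight spaces of $T_G$
are the spans of the cosets of $G'$.

\begin{thm}
\label{thm:bases}
Suppose that $p$ is odd and $kG\cong kH$. Then the two algebras can be identified
in such a way that $T_G$ and $T_H$ are linked in $\Aut(kG)$.
\end{thm}

\begin{proof}
Begin with any identification $A=kG=kH$, and let $J$ be the radical of the local
algebra $A$. Inversion in $G$ and in $H$ defines two anti-automorphisms $s_G$ and
$s_H$ of $A$. Each has square $1$ and acts as $-1$ on $J/J^2$. The automorphism
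$u=s_Hs_G$ acts trivially on every $J^i/J^{i+1}$, so its order is a power of $p$.
Since $p$ is odd, some power $w$ of $u$ satisfies $w^2=u$. From $s_Gws_G=w^{-1}$ we
get $ws_Gw^{-1}=s_H$. Replacing the basis $H$ by $w^{-1}(H)$, we may assume that
$s_G=s_H$.

Let $\cG=\Aut(A)$, and let $\theta$ be conjugation by $s_G$. It inverts both $T_G$
and $T_H$. Let $\cG_0$ be the stabilizer of the unique $k$-algebra homomorphism
$A\to k$. The group scheme $\cG$ acts on the spectrum of the largest commutative
quotient of $A$, which is $k[G/G']=k[H/H']$. Each of $T_G$ and $T_H$ acts simply
transitively on this scheme. Hence the scheme is $\cG/\cG_0$, and $T_G$ and $T_H$
are admissible.

An element $\xi\in\Lie(\cG_0)$ is a derivation of $A$ with values in $J$, so it
preserves each power of $J$. If $\xi$ is odd, then it anticommutes with $s_G$. As
$s_G$ is the scalar $-1$ on $J/J^2$, the derivation $\xi$ is zero on $J/J^2$. It
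follows that $\xi(J^i)\subset J^{i+1}$ for all $i$, so $\xi$ is nilpotent. Thus
Hypothesis \ref{hyp:odd} holds, and Theorem \ref{thm:linked} applies.
\end{proof}

\section{Commutator subgroups and character degrees}
\label{s:main}

We now prove the theorems of the introduction. We start with a degeneration
statement which is valid for every prime $p$.

Let $G$ be a finite $p$-group, and put $Q=G/G'$. We keep the notation of
\S\ref{s:deform}. The cosets of $G'$ give a grading $M=\bigoplus_{a\in Q}M_a$,
which defines an embedding $f_0\colon T\to\Gamma$ of the diagonalizable $W$-group
scheme with character group $Q$. Thus $T_k=T_G$. The centralizer of $T$ is
$L=\prod_a\GL(M_a)$, and $\Alg^T$ is the scheme of products which respect the
grading. Let $O^{\mathrm{gr}}\subset\Alg^T$ be the $L_K$-orbit of $\mu_0$.

Every homomorphism $f\colon T_k\to\Aut(kG)$ makes $kG$ into a $Q$-graded algebra,
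which we denote by $(kG,f)$.

\begin{thm}
\label{thm:degen}
Suppose that $f$ and $f_0$ lie in the same connected component of
$\Hom(T_k,\Aut(kG))$. Then $(kG,f)$ is isomorphic, as a graded algebra, to a
$k$-point of the closure of $O^{\mathrm{gr}}$ in $\Alg^T$.
\end{thm}

\begin{proof}
The differential of the orbit map $\Gamma_K\to\Alg_K$ is surjective, and it stays
surjective on $T$-invariants. Hence $O^{\mathrm{gr}}$ is open in $\Alg^T$.

Let $y_0$ and $y$ be as in Lemma \ref{lem:branch}, and let $Y^{\mathrm{sm}}$ be the
$\Gamma$-stable open subscheme on which $Y$ is smooth over $W$. The map $Y\to X$ is
an isomorphism above $O$, so $T$ fixes the generic point of $y_0$. Since $Y^T$ is
closed, $y_0$ is a $W$-point of $(Y^{\mathrm{sm}})^T$. Let $Y_1$ be the connected
component of $(Y^{\mathrm{sm}})^T$ containing it. By Lemma \ref{lem:fixed}, $Y_1$
is smooth over $W$, and hence irreducible. The inverse image of $O^{\mathrm{gr}}$
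in $Y_1$ is open and nonempty. So $Y_1$ maps into the closure of $O^{\mathrm{gr}}$.

Let $\mathcal{E}$ be the connected component in the statement. Weight
multiplicities are constant on $\mathcal{E}$, so all its points are conjugate to
$f_0$ in $\Gamma_k$. Consider
$$P=\{v\in\Gamma_k : v^{-1}f_0v\in\mathcal{E}\}.$$
This is a torsor over $\mathcal{E}$ under the connected group $L_k$, so it is
connected. If $v\in P(k)$, then $v^{-1}f_0(T_k)v$ is a connected subgroup scheme of
$\Aut(kG)$. It fixes $y$ by Lemma \ref{lem:branch}(2), which means that $vy$ lies
in $(Y^{\mathrm{sm}})^T$. As $P$ is connected and contains $1$, we conclude that
$vy\in Y_1$ for all $v\in P(k)$.

Choose $v$ with $v^{-1}f_0v=f$. The image of $vy$ in $\Alg^T$ is $vx$, and $v$ is an
isomorphism from $(kG,f)$ to the graded algebra defined by $vx$.
\end{proof}

\medbreak
\noindent{\bf Proof of Theorem \ref{thm:main2}.}
By Theorem \ref{thm:bases}, we may assume that $kG=kH$ and that there is an
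isomorphism $f\colon T_G\to T_H$ lying in the connected component of $f_0$. Let
$\iota\colon G/G'\to H/H'$ be the inverse of the induced map on character groups.
The component of degree $a$ in $(kG,f)$ is then spanned by the coset $\iota(a)$.

For a $Q$-graded algebra $A$ over a field and a subgroup $U\supset G'$, put
$A_U=\bigoplus_{a\in U/G'}A_a$. Let $z_U(A)$ be the dimension of the center of
$A_U$. Given $U_1,V_1,\ldots,U_s,V_s$, let $m(A)$ be the codimension in $A$ of the
span of all elements
$$b(uv-vu)b',\qquad b,b'\in A,\quad u\in A_{U_i},\quad v\in A_{V_i},\quad
1\le i\le s.$$
The first number is the dimension of a kernel and the second that of a cokernel. In
both cases the linear map depends polynomially on the structure constants. So $z_U$
and $m$ are upper semicontinuous on $\Alg^T$, and they are constant on
$O^{\mathrm{gr}}$.

For the group algebra of $G$ over any field, with its standard grading, we have
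$$z_U=\cl(U),\qquad m=\bigl|G:[U_1,V_1]\cdots[U_s,V_s]\bigr|.$$
Indeed, the $U_i$ and $V_i$ are normal in $G$, and the ideal generated by the
elements $uv-vu$ is the kernel of the map to the group algebra of
$G/\prod_i[U_i,V_i]$. The corresponding formulas hold for $H$. Applying Theorem
\ref{thm:degen}, we obtain
\begin{equation}
\label{eq:ineq}
\cl(U^\iota)\ge\cl(U),\qquad
\Bigl|H:\prod_i[U_i^\iota,V_i^\iota]\Bigr|\ge\Bigl|G:\prod_i[U_i,V_i]\Bigr|.
\end{equation}

Composition with $f^{-1}$ shows that $f^{-1}\colon T_H\to T_G$ and the inclusion of
$T_H$ lie in the same connected component of $\Hom(T_H,\Aut(kH))$. We may therefore
exchange $G$ and $H$ and replace $\iota$ by $\iota^{-1}$. This reverses both
inequalities in (\ref{eq:ineq}). Since $|G|=|H|$, the theorem follows. \qed

\medbreak
\noindent{\bf Proof of Theorem \ref{thm:main1}.}
Let $\mathcal{S}$ be the set of pairs $(U,V)$ of subgroups of $G$ containing $G'$.
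We identify it with the corresponding set for $H$ by means of Theorem
\ref{thm:main2}. For a linear character $\lambda\colon G'\to\C^*$, put
$$\Sigma(\lambda)=\{(U,V)\in\mathcal{S} : [U,V]\subset\ker\lambda\}.$$
For any subset $\Sigma\subset\mathcal{S}$, the number of $\lambda$ with
$\Sigma(\lambda)\supset\Sigma$ is
$$\Bigl|G':[G',G']\prod_{(U,V)\in\Sigma}[U,V]\Bigr|.$$
By Theorem \ref{thm:main2}(2), this number is the same for $G$ and $H$. By
inclusion and exclusion, so is the number of $\lambda$ with
$\Sigma(\lambda)=\Sigma$.

We next check that $\Sigma(\lambda)$ determines the degrees of the irreducible
characters of $G$ lying over $\lambda$. The inertia group $I$ of $\lambda$ is the
largest subgroup $U$ with $(U,G')\in\Sigma(\lambda)$. In $I/\ker\lambda$, the
subgroup $G'/\ker\lambda$ is central and contains all commutators. The inverse
image $R$ of the center of $I/\ker\lambda$ is the largest subgroup $U$ with
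$(U,I)\in\Sigma(\lambda)$.

Let $\psi$ be an irreducible character of $I$ lying over $\lambda$. If $g\in I$
does not lie in $R$, there is an $h\in I$ with $\lambda([g,h])\ne1$. The equation
$\psi(g)=\psi(h^{-1}gh)=\lambda([g,h])\psi(g)$ then gives $\psi(g)=0$. On $R$ we
have $|\psi|=\psi(1)$, so $\psi(1)^2=|I:R|$. By the Clifford correspondence, every
irreducible character of $G$ lying over $\lambda$ has degree
$$d(\lambda)=|G:I|\cdot|I:R|^{1/2}.$$

The sum over all $\lambda$ of the induced characters $\mathrm{Ind}_{G'}^G\lambda$
is the regular character of $G/G''$. Hence the number of irreducible characters of
$G/G''$ of degree $\delta$ equals
$$\delta^{-2}\cdot|G:G'|\cdot\#\{\lambda : d(\lambda)=\delta\}.$$
This is the same for $G$ and $H$, so $\C[G/G'']\cong\C[H/H'']$. If $G''=1$, then a
comparison of dimensions gives $H''=1$. \qed

\begin{rem}
The assumption that $p$ is odd enters only through \S\ref{s:tori}. The conclusions
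of Theorems \ref{thm:main1} and \ref{thm:main2} hold for $p=2$ whenever $T_G$ and
$T_H$ are linked for some identification $kG=kH$. We do not know whether such an
identification always exists.
\end{rem}

\begin{rem}
Taking components of degree $1\in Q$ in Theorem \ref{thm:degen} shows that $kH'$ is
a degeneration of $KG'$. It does not show that $kH'\cong kG'$, so the argument
cannot simply be repeated along the derived series. For this reason we do not
settle Question \ref{q:degrees} for groups of derived length at least $3$.
\end{rem}

\section{Further invariants}
\label{s:further}

We record some other consequences of the main theorems. Only the last one assumes
that $G$ is metabelian.

\begin{thm}
\label{thm:further}
Suppose that $p$ is odd and $kG\cong kH$.
\begin{enumerate}
\item One has $|G''|=|H''|$, $|[G',G]|=|[H',H]|$ and $\cl(G')=\cl(H')$.
\item There is a bijection between the maximal subgroups of $G$ and those of $H$
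which preserves class numbers and the orders of derived subgroups.
\item For every abelian group $D$, the groups $G$ and $H$ have the same number of
abelian normal subgroups with quotient isomorphic to $D$. In particular, $G$ is
abelian-by-cyclic if and only if $H$ is.
\item The groups $G$ and $H$ have the same number of irreducible complex characters
of degree $p$.
\item If $G$ is metabelian, then $G'\cong H'$.
\end{enumerate}
\end{thm}

\begin{proof}
Parts (1), (2) and (3) are special cases of Theorem \ref{thm:main2}, since all the
subgroups involved contain the derived subgroup.

An irreducible character of $G$ of degree $p$ is induced from a linear character of
a maximal subgroup $U$. As $U$ is normal, the kernel of this character contains
$U'$, and hence $G''$. So (4) follows from Theorem \ref{thm:main1}.

In (5), the group $H'$ is abelian by Theorem \ref{thm:main1}. The successive
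quotients of the dimension series of $G'$ and $H'$ are isomorphic by
\cite[Prop.~2.4]{MS}. For an abelian $p$-group $N$, the nontrivial such quotients
are the groups $N^{p^i}/N^{p^{i+1}}$, and their orders determine $N$.
\end{proof}

\section{Appendix: Proof of Theorem \ref{thm:unobs}}
\label{s:appendix}

The usual obstructions to extending a deformation of $\Z G$ lie in its third
Hochschild cohomology group, which need not vanish. We deform the group ring over
connective complex $K$-theory instead, where the obstruction group is zero.
Removing obstructions by a parity argument of this kind is a familiar device in
homotopy theory.

We use the language of \cite{HA}. Commutative rings are $\mathbb{E}_\infty$-ring
spectra, algebras are $\mathbb{E}_1$-algebras, and tensor products and pullbacks
are derived. Let $E=ku$ be the connective cover of the periodic complex $K$-theory
spectrum $KU$, so that $\pi_0E=\Z$. Put $\Lambda=E[G]$. We need three known
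results.

\begin{enumerate}
\item[(A)] For a finite group $C$, the group $KU^i(BC)$ vanishes for odd $i$
\cite{At,AS}.
\item[(B)] For a $\Lambda$-bimodule $N$ over $E$, the space of $E$-algebra sections
of the trivial square-zero extension $\Lambda\oplus N\to\Lambda$ is the space of
bimodule maps to $N$ from the fibre of $\Lambda\otimes_E\Lambda\to\Lambda$
\cite[Thm.~7.3.5.1]{HA}. The same holds with $\Z$ in place of $E$.
\item[(C)] Let $R=R_0\times_{R_{01}}R_1$ be a pullback of connective commutative
rings in which the maps to $R_{01}$ are surjective on $\pi_0$. Base change
identifies connective $R$-modules with pairs of connective modules over $R_0$ and
$R_1$, together with an equivalence of their base changes to $R_{01}$
\cite[\S 16.2]{SAG}. This equivalence is symmetric monoidal, so the same holds for
connective algebras.
\end{enumerate}

The first step is to compute two groups of derivations. For $j\ge1$, let
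$P_j=E\oplus\Sigma^jE$ be the trivial square-zero extension. Let $D^j(E)$ be the set
of homotopy classes of $E$-algebra sections of
$\Lambda\otimes_EP_j\to\Lambda$. Since $\pi_0$ and $\pi_{-1}$ of $\Sigma^j\Lambda$
vanish, (B) identifies $D^j(E)$ with $\pi_{-j-1}$ of the spectrum of bimodule
endomorphisms of $\Lambda$. The bimodule $\Lambda$ is induced from the diagonal
subgroup of $G\times G$. So this spectrum consists of the homotopy fixed points of
$G$ acting on $\Lambda$ by conjugation, and
\begin{equation}
\label{eq:der}
D^j(E)=\bigoplus_{g}E^{j+1}(BC_G(g)),
\end{equation}
where $g$ runs over representatives of the conjugacy classes. The same formula
holds for $\Z$, compatibly with base change along $E\to\Z$.

Every class in $H^2(BC,\Z)$ is pulled back from the generator of
$H^2(\C P^\infty,\Z)$, which lifts to $E^2(\C P^\infty)$. Next, let
$E'=\tau_{\le-2}KU$ be the cofibre of $E\to KU$, and consider the exact sequence
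$$KU^2(BC)\longrightarrow (E')^2(BC)\longrightarrow E^3(BC)\longrightarrow
KU^3(BC).$$
Here $(E')^2(BC)=H^0(BC,\pi_{-2}KU)=\Z$, and the first map is surjective by
comparison with a point. The last term is zero by (A). From (\ref{eq:der}) we
conclude that
\begin{equation}
\label{eq:vanish}
D^1(E)\to D^1(\Z)\ \text{ is surjective},\qquad D^2(E)=0.
\end{equation}

The second step is to construct the base rings. Work with $\N^r$-graded
$E$-modules. The monoid ring $E[\N^r]$ is a graded commutative ring with one copy
of $E$ in each weight. Let $I\subset\N^r$ be finite, nonempty and downward closed.
The modules supported outside $I$ form a tensor ideal. Hence the functor $\tau_I$
which replaces all weights outside $I$ by zero preserves commutative rings. Put
$E_I=\tau_IE[\N^r]$. After forgetting the grading, this is an augmented commutative
$E$-algebra with
$$\pi_0E_I=\Z[t_1,\ldots,t_r]/(t^m : m\notin I).$$

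Suppose that $I'=I\cup\{m\}$ is also downward closed, where $m\notin I$. We claim
that there is a pullback square of augmented commutative $E$-algebras
\begin{equation}
\label{eq:square}
\vcenter{\xymatrix{
E_{I'}\ar[r]\ar[d]&E_I\ar[d]\\
E\ar[r]&P_1.
}}
\end{equation}
To see this, put $P=\tau_{I'}(E_I\otimes_{E_{I'}}E)$ in the lower right corner. The
fibre of the top map is a copy $E(m)$ of $E$ in weight $m$. The fibre of the bottom
map is $\tau_{I'}(E(m)\otimes_{E_{I'}}E)$. This is again $E(m)$, because $m$ is
maximal in $I'$. So the square is a pullback, and $P$ consists of $E$ in weight $0$
and $\Sigma E$ in weight $m$. Since $2m\notin I'$, a graded commutative $E$-algebra
of this shape is obtained by applying $\tau_{I'}$ to the free commutative
$E$-algebra on $\Sigma E(m)$. It is therefore unique, and $P\simeq P_1$.

By a \emph{deformation} over $E_I$ we mean a connective $E_I$-algebra $\cB$ with an
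equivalence $\cB\otimes_{E_I}E\simeq\Lambda$. The module $E_I$ has a finite
filtration with quotients $E$, so an $E_I$-module whose base change to $E$ vanishes
is zero. Lifting the basis $G$, we see that $\cB$ is free over $E_I$. Thus
$\pi_0\cB$ is an ordinary deformation of $\Z G$ over $\pi_0E_I$.

The third step treats first order deformations. Take $I=\{0\}$ in
(\ref{eq:square}), with $m$ a standard basis vector. By (C), deformations over
$E_{I'}=E\times_{P_1}E$ are obtained by gluing two copies of $\Lambda$ along an
automorphism of the $P_1$-algebra $\Lambda\otimes_EP_1$ lying over the identity of
$\Lambda$. Such automorphisms are classified by $D^1(E)$. The same description
applies over $\Z$, where the pullback is the ring of dual numbers. By
(\ref{eq:vanish}), each first order deformation $\mu_0+t_ic_i$ of $\Z G$ is
therefore $\pi_0$ of a deformation of $\Lambda$. Let $I_1$ be the set of weights of
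total degree at most $1$. Taking the fibre product over $\Lambda$ of these $r$
deformations, we obtain a deformation over $E_{I_1}$ whose $\pi_0$ has the product
$\mu_0+\sum_it_ic_i$.

The last step is to show that every deformation $\cB$ over $E_I$ extends to
$E_{I'}$. By (C) and (\ref{eq:square}), it suffices to prove that the
$P_1$-algebra $\cB_1=\cB\otimes_{E_I}P_1$ is equivalent to $\Lambda\otimes_EP_1$.
We have $P_1=E\times_{P_2}E$. Tensoring this pullback over $P_1$ with $\cB_1$ gives
$$\cB_1\simeq\Lambda\times_{\Lambda\otimes_EP_2}\Lambda,$$
where the two maps are $E$-algebra sections of $\Lambda\otimes_EP_2\to\Lambda$.
They are homotopic as sections, because $D^2(E)=0$. Hence $\cB_1\to\Lambda$ has an
$E$-algebra section, which extends to a map of $P_1$-algebras
$\Lambda\otimes_EP_1\to\cB_1$. This map becomes an equivalence after base change to
$E$. As $P_1$ is an extension of $E$ by $\Sigma E$, it is an equivalence.

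Starting from $I_1$, we now add the remaining weights one at a time, in order of
total degree. On $\pi_0$ this produces compatible deformations of $\Z G$ over the
rings $\Z[t_1,\ldots,t_r]/(t_1,\ldots,t_r)^n$ for $n\ge2$. Choosing compatible
bases and passing to the limit gives the product required in Theorem
\ref{thm:unobs}. \qed

\end{document}
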